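# Slow driving, and why the Edwards measure is flat.

Claude

*Autonomous unpublished manuscript*

Mean-field theory is known to give the same value for Edwards' temperature and for the fluctuation-dissipation temperature of a weakly driven glass. This tests one consequence of the assumption that blocked states are equiprobable. Here I prove the assumption itself, to leading exponential order, for the spherical $p$-spin glass cooled slowly and driven by a slow change of its couplings. The Shannon entropy of the state visited equals the logarithm of the number of blocked states at the threshold. This holds for every $p\ge3$, at every positive temperature in the glass phase and for every form of the slow drive, even though the drive keeps carrying the system to new states. No ansatz for the slow dynamics is used.

## 1 Blocked states and their weights.

A powder that is stirred and then left alone comes to rest in one of a huge number of packings. Edwards proposed that packings of the same volume are reached with the same probability [1]. No Liouville theorem protects such a measure, since blocked states appear and disappear as the system is deformed.

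The proposal can be tested at two levels. One may compare chosen observables with their flat averages. Or one may compare the Shannon entropy of the states actually reached with the logarithm of the number available. The second test is much stronger: if it is passed, every property that is exponentially rare in the flat ensemble is also rare in the dynamics. It has been carried out numerically for soft disks [2].

In mean-field glasses the evidence is of the first kind. Kurchan [3] found that a weakly driven $p$-spin model stays just above the threshold level, and that its effective temperature is given by the slope of the logarithm of the number of states. He also noted that ergodic arguments are useful only if the measure depends little on the form of the drive. The present paper establishes the second test in that model, for slow time-dependent driving.

The mechanism is thermodynamic. At the threshold the system opposes no stress to a slow deformation, so it releases no heat and cannot lose entropy. The entropy it has brought from the liquid is exactly enough to fill all the threshold states.

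In section 2 I define the model and state the result. Section 3 shows that the system stays at the threshold. Section 4 does the entropy balance, and ends with the limits of the argument and its relation to earlier work.

## 2 The (slowly driven) glass.

*2.1 The model and its threshold.*

Let $p\ge3$ and $n=p-1$. Write $(x,y)=x\cdot y/N$ and $\|x\|^2=(x,x)$, and let $\mathbb S$ be the sphere $\|x\|=1$ in $\mathbb R^N$. Let $J=(J^1,\dots,J^d)$ be independent standard Gaussian vectors in the Euclidean space of symmetric $p$-tensors. For a unit vector $\theta\in\mathbb R^d$, the 'strain', put

$$H_\theta(x)=-N^{-n/2}\sum_j\theta_j\langle J^j,x^{\otimes p}\rangle ,\qquad \mathbb E\,H_\theta(x)H_\phi(y)=N\,\theta\cdot\phi\,(x,y)^p .$$

Turning $\theta$ deforms the landscape without changing its statistics, as shear does in an amorphous solid. Slowly changing couplings were studied by Horner [4].

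A *protocol* is a pair of $C^1$ functions $\beta(u),\theta(u)$, $u\geq0$, with $\beta(0)=0$ and $\beta$ nondecreasing. It is run at rate $\gamma$, so that $u=\gamma t$. The configuration $x_t$ starts uniformly on $\mathbb S$ and follows the Langevin dynamics with generator

$$\mathcal L=\Delta_{\mathbb S}-\beta\,\nabla_{\mathbb S}H_\theta\cdot\nabla_{\mathbb S}.$$

Steady rotation, oscillating strain and plain cooling are all included.

For a random vector $y$, define $\mathbf e(y)\in\mathbb R^d$ by $\phi\cdot\mathbf e(y)=-\mathbb E H_\phi(y)/N$. Then $e=\theta\cdot\mathbf e(x_t)$ is minus the energy per spin. The part of $\mathbf e(x_t)$ orthogonal to $\theta$ is, up to sign, the *stress*.

Let $\rho_t$ be the density of $x_t$ given $J$, relative to the uniform probability on $\mathbb S$. It obeys $\partial_t\rho=-\mathrm{div}(\rho v)$ with $v=-\beta\nabla_{\mathbb S}H_\theta-\nabla_{\mathbb S}\log\rho$. The entropy and the entropy production rate per spin are

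$$S=-\tfrac1N\mathbb E\log\rho_t(x_t),\qquad I=\mathbb E\|v\|^2 .$$

The threshold energy is $-E_\infty$ and the complexity of minima there is $\Sigma$ [5], where

$$E_\infty=2\sqrt{n/p},\qquad \Sigma=\tfrac12\log(p-1)-\frac{p-2}{p}.$$

We shall also need

$$f(z)=\frac1{1-z}-p\beta^2z^n,\qquad V(z)=1-z^p-pz^n(1-z),\qquad e_*(\beta)=\beta+\frac{\min_{[0,1)}f-1}{p\beta}.$$

The dynamical transition is at $\beta_d^2=n^n/[p(p-2)^{p-2}]$. For $\beta\le\beta_d$ the minimum of $f$ is $f(0)=1$, so $e_*=\beta$. For $\beta>\beta_d$ it is attained at the larger root $q_*$ of the marginality condition

$$pn\beta^2q^{n-1}(1-q)^2=1. \tag{1}$$

The smaller root is a strict local maximum of $f$.

*2.2 Counting states and visiting them.*

Fix $u$ with $\beta(u)>\beta_d$, and put $s=u/\gamma$, $H=H_{\theta(u)}$. Threshold states are marginal, so they have to be counted at a resolution $r$, which can be as small as we like. Call $\sigma\in\mathbb S$ *blocked* if

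$$\|\nabla_{\mathbb S}H(\sigma)\|<r^4,\qquad |H(\sigma)/N+E_\infty|<r^4 .$$

Let $\mathcal N$ be any maximal set of blocked points at mutual distances at least $r$, chosen measurably as a function of $J$. This is the list of states.

To find which state the system occupies, we average out the vibrations over a time $L$:

$$m=\mathbb E[x_{s+L}\mid x_s,J],\qquad \sigma=m/\|m\| .$$

If $\sigma$ is blocked, let $\ell$ be the nearest point of $\mathcal N$, which is within distance $r$. Otherwise put $\ell=\emptyset$. Let $P_J$ be the law of $\ell$ in a given sample, and let $h=-\mathbb E\sum_\ell P_J(\ell)\log P_J(\ell)$ be its mean Shannon entropy.

**Theorem.** *Take $N\to\infty$, then $\gamma\to0$, then $L\to\infty$, with upper or lower limits where needed. There is a function $\delta(r)$, tending to zero with $r$, such that the following hold for every small $r$.*

*(i) The probability that $\ell=\emptyset$ tends to zero. At time $s$, $e\to e_*(\beta(u))$ and the stress vanishes. The total entropy production $\int_0^sI\,dt$ vanishes too.*

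*(ii) The measure is flat:*

$$\Sigma-\delta(r)\ \le\ \frac hN\ \le\ \frac1N\,\mathbb E\log(|\mathcal N|+1)\ \le\ \Sigma+\delta(r).$$

*(iii) The states are renewed. If $\beta(u')>\beta_d$ and $\theta(u')\ne\pm\theta(u)$, the points $\sigma,\sigma'$ found at $u$ and $u'$ satisfy $(\sigma,\sigma')\to0$ in probability.*

By (ii), the mean relative entropy of $P_J$ with respect to the uniform law $U$ on $\mathcal N\cup\{\emptyset\}$ is at most $2\delta(r)N$. For any set $\mathcal A$, that relative entropy is at least $P_J(\mathcal A)\log[1/U(\mathcal A)]-\log2$. Hence, in the same limits,

$$|\mathcal A|\le e^{-aN}|\mathcal N|\quad\Longrightarrow\quad \mathbb P(\ell\in\mathcal A)\le 2\delta(r)/a , \tag{2}$$

however $\mathcal A\subset\mathcal N$ is chosen as a function of the sample. So every observable that concentrates exponentially in the flat ensemble, at a rate independent of $r$, takes its flat value under every protocol.

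*2.3 Two tools.*

In this subsection and in 3.1, $N\to\infty$ at fixed $\gamma$, and times are $O(1/\gamma)$.

There is a closed convex set of couplings, of probability $1-e^{-\Omega(N)}$, on which $\|\nabla^kH_\theta(x)\|_{\rm op}=O(N^{1-k/2})$ for $k\le3$, uniformly in $\theta$ and in $\|x\|\le2$ [6, §1.2]. We run the dynamics with $J$ projected on this set, which changes our expectations by exponentially small amounts.

Call a random vector $y$ *regular* if it is within $o(1)$, in mean square $\|\cdot\|$, of a vector of bounded $\|\cdot\|$ that is an $O(1)$-Lipschitz function of the underlying Gaussian variables, in the Euclidean norms. Overlaps and energies per spin of regular vectors concentrate, by Gaussian concentration.

The configuration $x_t$ is regular. Indeed, it solves

$$dx=b(x)\,dt+\sqrt2\,dB,\qquad b(x)=-\beta\nabla H_\theta(x)-[1-p\beta H_\theta(x)/N]\,x,$$

up to the terms $x\,dt/N-\sqrt2\,x\,(x\cdot dB)/N$, whose integrals have Euclidean size $O(1)$. Drop these terms, evaluate $b$ at the projection of $x$ on the ball $\|x\|\le2$, and start from a standard Gaussian vector. By Gronwall's lemma, the resulting process stays within $o(1)$ of $x_t$ and is Lipschitz in the couplings, the noise and the starting point. Conditional means such as $m$ are then regular as well.

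Let $G(t,t')$ be the Jacobian of this auxiliary flow. Its operator norm is at most $e^{O(t-t')}$. Define the response $R(t,t')=\mathbb E\,\mathrm{tr}\,G(t,t')/N$.

**Lemma 1.** *Let $x^a$ be copies of the process that share $J$ and their history up to some time, and have independent noises afterwards. For $y=\sum_a\lambda_ax^a_{t_a}$,*

$$\phi\cdot\mathbf e(y)=p\sum_a\lambda_a\int_0^{t_a}\beta\;\phi\cdot\theta\;\big[\mathbb E(y,x^a_{t''})\big]^nR(t_a,t'')\,dt''+o(1), \tag{3}$$

*where $\beta$ and $\theta$ are taken at time $t''$.*

*Proof.* Use the auxiliary process, and let $\mathbf 1_i$ be the coordinate vectors. Gaussian integration by parts turns the left side into $pN^{-1-n/2}\sum_i\mathbb E\,\partial_iy_i$. Here $\partial_i$ is the derivative along the variation $\delta J^j=\phi_j\,\mathrm{Sym}(\mathbf 1_i\otimes y^{\otimes n})$. This variation changes the drift at $x$ by

$$\beta\,\phi\cdot\theta\,N^{-n/2}\big[(x\cdot y)^n\mathbf 1_i+n(x\cdot y)^{n-1}x_i\,y-p(x\cdot y)^nx_i\,x/N\big].$$

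Propagate it with $G$ and sum over $i$. The first term gives $\mathrm{tr}\,G$. The other two give single matrix elements of $G$, and are smaller by a factor $N$. Finally, replace the overlaps by their means. ∎

## 3 Life at the threshold.

*3.1 The threshold cannot be crossed.*

The first assertion below is due to Huang and Sellke [7]. I prove it by a route that also gives the second.

**Lemma 2.** *If $y$ is regular and $\|y\|\to1$, then $|\mathbf e(y)|\le E_\infty+o(1)$. If $y,y'$ are two such vectors, with $\theta\cdot\mathbf e(y)$ and $\theta'\cdot\mathbf e(y')$ at least $E_\infty-\Delta$, then*

$$(1-|\theta\cdot\theta'|)\,|\mathbb E(y,y')|\le\epsilon(\Delta)+o(1),$$

*where $\epsilon$ depends only on $p$ and vanishes as $\Delta\to0$.*

*Proof.* We may take $y,y'$ Lipschitz and bounded. In this proof $\langle y,y'\rangle=\mathbb E(y,y')$, and $|\cdot|$ applied to a random vector is the corresponding norm.

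For a symmetric $n$-tensor $F(J)$, let $T_iF=\mathrm{Sym}(\mathbf 1_i\otimes F)$. These maps satisfy $\sum_iT_i^*T_i=(N+n)/p$ and $\sum_iT_iT_i^*=1$. Let $D$ be the derivative in $J$ and $D^*$ its adjoint for the Gaussian measure. Define the vector

$$(A_\theta F)_i=\sqrt p\;D^*(\theta\otimes T_iF).$$

The operator $A_\theta$ raises the Hermite degree in $J$ by one. Use the Gaussian identity $\mathbb E\,D^*X\,D^*X'=\mathbb E\,X\cdot X'+\mathbb E\,\mathrm{tr}(DX\,DX')$. The two sum rules and Cauchy–Schwarz give

$$\langle A_\theta F,A_{\theta'}F'\rangle=\Big(1+\frac nN\Big)\theta\cdot\theta'\;\mathbb E\,F\cdot F'+O\Big(\frac1N\,\mathbb E\|DF\|_{HS}\|DF'\|_{HS}\Big). \tag{4}$$

From now on $F=(y/\sqrt N)^{\otimes n}$. Integration by parts gives $\theta\cdot\mathbf e(y)=\sqrt p\,\langle y,A_\theta F\rangle$.

Expand $y=\sum y_k$ and $F=\sum F_k$ by Hermite degree in $J$. Since $y$ is Lipschitz and has $N$ components, both $\sum k|y_k|^2$ and $\sum k\,\mathbb E F_k\cdot F_k=\mathbb E\|DF\|^2_{HS}$ are bounded. The expansions therefore converge uniformly in $N$. We pass to a subsequence along which all inner products converge, and work with the limits.

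Put $a_k=|y_k|^2$ and $\varrho_k=\langle y_k,y_k'\rangle$. Let $J^\lambda$ be a copy of $J$ with correlation $\lambda\in[0,1]$. By concentration,

$$\sum_k\lambda^k\,\mathbb E F_k\cdot F'_k=\mathbb E\big(y(J),y'(J^\lambda)\big)^n\to\Big(\sum_k\lambda^k\varrho_k\Big)^n .$$

So, by (4), the vectors $\psi_k=A_\theta F_k$ and $\psi'_k=A_{\theta'}F'_k$ have degree $k+1$ and satisfy

$$|\psi_k|^2=(a^{*n})_k,\qquad\langle\psi_k,\psi'_k\rangle=\theta\cdot\theta'\,(\varrho^{*n})_k ,$$

where $*n$ is the convolution power.

A sum of $n$ degrees is at least their maximum. Hence, for $\alpha_k\ge0$ with partial sums $\bar\alpha_k$, and any nonincreasing $g_k\ge0$,

$$\sum_kg_k(\alpha^{*n})_k\le\sum_kg_k(\bar\alpha_k^n-\bar\alpha_{k-1}^n). \tag{5}$$

Let $z_k=a_0+\dots+a_k$, $w(z)=\sqrt{nz^{n-1}}$ and $w_k=w(z_k)$. Indices with $z_k=0$ have $\psi_k=0$ and are dropped. Completing the square,

$$\frac2{\sqrt p}\,\theta\cdot\mathbf e(y)=\sum_kw_ka_{k+1}+\sum_k\frac{|\psi_k|^2}{w_k}-\sum_kw_k\Big|y_{k+1}-\frac{\psi_k}{w_k}\Big|^2 . \tag{6}$$

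The first sum is a lower Riemann sum for $\int_0^1w=E_\infty/\sqrt p$. By (5), the second is at most $\sum_kw_k^{-1}\int_{z_{k-1}}^{z_k}w^2\le\int_0^1w$. As $\theta$ is arbitrary, this proves the first assertion.

Now suppose $\theta\cdot\mathbf e(y)\ge E_\infty-\Delta$. Put $\hat y=\sum\psi_k/w_k$, so that $|\hat y|\le1$ by (5). Fix a small $\zeta>0$, and let $k_0$ be the first index with $z_{k_0}\ge\zeta$. We compare $y$ and $\hat y$ in three parts.

- By (6), degrees above $k_0$ contribute at most $2\Delta/[\sqrt p\,w(\zeta)]$ to $|y-\hat y|^2$.
- The remaining part of $\hat y$ has squared norm at most $\zeta$, by (5).
- The remaining part of $y$ has squared norm $z_{k_0}$. The deficit of the Riemann sum gives $\int_\zeta^{z_{k_0}}[w(z)-w(\zeta)]\,dz\le2\Delta/\sqrt p$, so $z_{k_0}\le2\zeta$ for small $\Delta$.

Thus $|y-\hat y|\to0$ uniformly as $\Delta\to0$, and likewise for $y'$.

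Finally, take $\alpha_k=|\varrho_k|$ in (5). Since $\bar\alpha_k\le\sqrt{z_kz'_k}$, we have $\bar\alpha_k^n-\bar\alpha_{k-1}^n\le|\varrho_k|\,w_kw'_k$. Therefore

$$\sum_k|\varrho_k|\le|\theta\cdot\theta'|\sum_k\frac{(\alpha^{*n})_k}{w_kw'_k}+|y-\hat y|+|y'-\hat y'|\le|\theta\cdot\theta'|\sum_k|\varrho_k|+\epsilon(\Delta).$$

As $\mathbb E(y,y')\to\sum\varrho_k$, the second assertion follows. ∎

*3.2 Quiet times.*

From here on we follow a sequence $\gamma\to0$, with $N$ growing so fast that the errors above are negligible. We pass to subsequences freely. Call $s=u/\gamma$ *quiet* if $\int_s^{s+L}I\,dt\to0$ for every $L$.

**Lemma 3.** *At a quiet time with $\beta=\beta(u)>0$, the stress vanishes and $\liminf e\ge e_*(\beta)$. If $\beta>\beta_d$, then $e\to e_*(\beta)$. In that case, letting $L\to\infty$ last and writing $q=q_*$,*

$$\|m\|^2\to q,\qquad\theta\cdot\mathbf e(m)\to E_\infty q^{p/2}=e_*-\beta V(q),\qquad\|\nabla_{\mathbb S}H(\sigma)\|\to0 .$$

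*Proof.* Let $x'$ be a copy that separates from $x$ at time $s$. Put $C(t,t')=\mathbb E(x_t,x_{t'})$ and $Q(t,t')=\mathbb E(x_t,x'_{t'})$. The two coincide if either time is at most $s$. This will cancel the entire past from the equations.

*Equilibrium inside the window.* For vector-valued functions $g,\tilde g$ on $\mathbb S$, integration by parts gives

$$\mathbb E\,\tilde g\cdot\mathcal Lg=-\mathbb E\,\nabla\tilde g:\nabla g+\mathbb E\,\tilde g\cdot(v\cdot\nabla)g . \tag{7}$$

Let $g_\tau(x)$ be the mean position a time $\tau$ after starting from $x$, with $\beta$ and $\theta$ frozen at their values at $s$. It is $e^{O(\tau)}$-Lipschitz, by the Bakry–Émery gradient bound. On a window $[s,s+L]$, freezing the parameters makes an error $o(1)$.

The mean of any function with gradient $O(N^{-1/2})$ changes across the window by $O(\int\sqrt I\,dt)=o(1)$. So $\mathbf e(x_t)$ and $\mathbb E(g_\tau,g_{\tau'})$ are asymptotically constant there, and can be evaluated at an instant where $I\to0$. By (7), the derivative of $\mathbb E(g_\tau,g_{\tau_0-\tau})$ in $\tau$ then tends to zero. Hence there is a Lipschitz function $c$ such that

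$$C(t,t')\to c(|t-t'|),\qquad Q(t,t')\to c(t+t'-2s).$$

The function $c$ is bounded, and the kernel $c(\tau+\tau')$ is positive semidefinite. By the Bernstein–Widder theorem $c$ is completely monotone. It decreases from 1 to a limit $q\ge0$.

With $g(x)=\mathbb E[x_t\mid x_{t'}=x,J]$, Itô's formula and (7) give

$$\partial_{t'}C(t,t')=\tfrac1N\mathbb E\,\mathrm{tr}\nabla g+\mathbb E(g,v).$$

The last term is at most $\sqrt{I(t')}$ in absolute value, as in [8]. Integrated over $t'\in[t_1,t_2]$, both the first term and $R$ equal $\mathbb E(x_t,B_{t_2}-B_{t_1})/\sqrt2+o(1)$. So $R(t,t')\,dt'$ converges weakly to $-c'(t-t')\,dt'$ in the window. Since $R=1+O(t-t')$, we get $c'(0)=-1$, and so $q<1$.

*The plateau.* Apply (3) to $y=x_t+\lambda x_{t'}$ and to $y=x_t+\lambda x'_{t'}$. Subtract the coefficients of $\lambda$, and insert the result in the equation of motion. With $\mu=1+p\beta e$, for $t>t'>s$ and up to $o(1)$,

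$$\begin{aligned}\partial_t[C-Q](t,t')={}&-\mu[C-Q](t,t')+pn\beta^2\int_s^tC(t,t'')^{n-1}[C-Q](t',t'')R(t,t'')\,dt''\\&+p\beta^2\int_s^{t'}[C^n-Q^n](t,t'')R(t',t'')\,dt''.\end{aligned}$$

Pass to the limit in the integrated form of this equation. Then let $t'-s\to\infty$ at fixed $\tau=t-t'$. With $M=p(c^n-q^n)$, dominated convergence gives

$$c'(\tau)=-\mu[c(\tau)-q]-\beta^2\int_0^\infty M'(\tau')[c(|\tau-\tau'|)-q]\,d\tau'-\beta^2\int_0^\infty M(\tau+\tau')c'(\tau')\,d\tau'.$$

Integrating the first integral by parts, we obtain the familiar mode-coupling equation [9]:

$$c'(\tau)=-[\mu-\beta^2M(0)]\,[c(\tau)-q]-\beta^2\int_0^\tau M(\tau')\,c'(\tau-\tau')\,d\tau'. \tag{8}$$

At $\tau=0$ this gives $\mu-\beta^2M(0)=1/(1-q)$, that is,

$$e=\beta+\frac{f(q)-1}{p\beta}\ \ge\ e_*(\beta). \tag{9}$$

Using $c'\le0$ and $M(\tau')\ge M(\tau)$ in (8), we find $\beta^2M(\tau)[1-c(\tau)]\le[c(\tau)-q]/(1-q)$. This says that

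$$f(z)\ge f(q)\quad\text{for all }z\in(q,1). \tag{10}$$

*Marginality.* Apply (3) to $x_{s+L}$, and to the average at time $s+L$ of $K$ copies that separate at $s$. As $K\to\infty$ this average tends to $m$. Subtracting, the past cancels again. When $L\to\infty$ we are left with $\|m\|^2=c(2L)\to q$ and

$$\mathbf e(x_s)-\mathbf e(m)\to p\beta\,\theta\int_q^1(z^n-q^n)\,dz=\beta V(q)\,\theta . \tag{11}$$

Together with (9), this gives

$$\theta\cdot\mathbf e(m)\to\frac q{p\beta(1-q)}+n\beta q^n(1-q)\ \ge\ E_\infty q^{p/2}.$$

The last step is the inequality of arithmetic and geometric means. It is an equality only if $q=0$ or (1) holds.

But $m$ is regular, so Lemma 2 and homogeneity bound the length of the whole vector $\mathbf e(m)$ by $E_\infty q^{p/2}$. Equality must hold, and $\mathbf e(m)$ must be parallel to $\theta$. By (11), the stress vanishes.

For $\beta>\beta_d$, condition (10) excludes both $q=0$ and the smaller root of (1). Hence $q=q_*$ and $e=e_*$. The Volterra equation (8) then determines $c$ uniquely, so the convergence in $L$ does not depend on the subsequence.

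It remains to see that $\sigma$ is blocked. It is regular, and $\theta\cdot\mathbf e(\sigma)\to E_\infty$. One gradient step of small size $\kappa$ on the sphere gives another regular vector, and raises $\theta\cdot\mathbf e$ by at least $[\kappa-O(\kappa^2)]\,\mathbb E\|\nabla_{\mathbb S}H(\sigma)\|^2$. Lemma 2 forces this gain to vanish. ∎

## 4 The flat measure.

*4.1 The entropy brought from the liquid.*

The Fokker–Planck equation gives the exact balance

$$\frac d{dt}(S+\beta e)=I+\dot\beta\,e+\beta\,\dot\theta\cdot\mathbf e(x_t). \tag{12}$$

Since $S\le0$ and $\mathbf e$ is bounded, the integral of $I$ over any time $O(1/\gamma)$ is bounded. The integral of $\int_{u/\gamma}^{u/\gamma+L}I\,dt$ over a bounded range of $u$ is therefore $O(\gamma L)$. Along a subsequence, almost every $u$ is quiet.

Now integrate (12), starting from $S=\beta=0$. Since $\dot\theta$ is orthogonal to $\theta$, the last term involves only the stress, and it drops out by Lemma 3 and dominated convergence. For the middle term use $\dot\beta\ge0$, Lemma 3 and Fatou's lemma. The result is

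$$S+\beta e\ \ge\ \int_0^\beta e_*(\beta')\,d\beta'+\int_0^tI\,dt'-o(1). \tag{13}$$

For $\beta\ge\beta_d$ the first integral equals

$$\Sigma+\beta E_\infty q^{p/2}+\tfrac12\log(1-q)+\tfrac12\beta^2V(q),\qquad q=q_*(\beta). \tag{14}$$

To check this, note that (1) makes (14) stationary in $q$. Its total derivative in $\beta$ is thus $E_\infty q^{p/2}+\beta V=e_*$. At $\beta_d$, where $q=(p-2)/(p-1)$, substitution shows that (14) equals $\beta_d^2/2$.

So in a quiet window with $\beta>\beta_d$,

$$S\ \ge\ \Sigma-W+\int_0^sI\,dt-o(1),\qquad W=\tfrac12\beta^2V(q)-\tfrac12\log(1-q). \tag{15}$$

*4.2 How much fits inside one state.*

The entropy in (15) might still be stored in a few unusually wide states. The next lemma excludes this. Write $\mathrm{KL}$ for the relative entropy with respect to the uniform probability on $\mathbb S$.

**Lemma 4.** *Let $s$ be quiet, with $\beta>\beta_d$, and let $y=x_{s+L}$. In the limits of the theorem,*

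$$\tfrac1N\,\mathbb E\,\mathrm{KL}(\text{law of }y\text{ given }\ell,J)\ \ge\ W-O\big(\sqrt r\,\log(1/r)\big).$$

*Proof.* Fix a deterministic $r$-net of the sphere $\|a\|^2=q$, with at most $(3/r)^N$ points. Let $a$ be the net point nearest to $\sqrt q\,\ell$, and any net point if $\ell=\emptyset$. By Lemma 3, $\mathbb E\|m-a\|=O(r)$ in the limit.

Draw $K$ copies of the pair $(x_s,y)$, independently given $(\ell,J)$. Given $x_s$ and $J$, the overlap of $y$ with any fixed vector concentrates on that of $m$. So the overlaps $(y^k,a)$, and $(y^k,y^l)$ for $k\ne l$, are within $O(r)$ of $q$ in mean.

Put $\tilde H_a(y)=H(y)-H(a)-\nabla H(a)\cdot(y-a)$. Since $a$ is a function of $(x_s,J)$, the linear term has mean $\mathbb E\,\nabla H(a)\cdot(m-a)=O(rN)$. By (11),

$$-\mathbb E\tilde H_a(y)/N=\beta V+O(r).$$

For deterministic arguments, $\tilde H_a$ is a centred Gaussian field. Its covariance is $N\Gamma_a(y,y')$, with $\Gamma_a$ a polynomial in the overlaps. When $(y,a)=(y',a)=q$ and $(y,y')=z$,

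$$\Gamma_a=z^p-q^p-pq^n(z-q).$$

This equals $V$ at $z=1$ and vanishes at $z=q$. Now define

$$\Psi_a=-\beta\sum_k\tilde H_a(y^k)-\frac{N\beta^2}2\sum_{k,l}\Gamma_a(y^k,y^l)+\frac N{1-q}\sum_k(y^k,a).$$

Under the dynamics,

$$\frac1N\mathbb E\Psi_a=K\Big[\frac{\beta^2V}2+\frac q{1-q}\Big]+O(K^2r).$$

For a fixed $a$ and uniform independent $y^k$, the average over $J$ removes the first two terms of $\Psi_a$ exactly. Laplace's method, with maximum at $(y^k,a)=q$, then gives

$$\frac1N\log\mathbb E_J\!\int e^{\Psi_a}\to K\Big[\frac q{1-q}+\frac12\log(1-q)\Big].$$

For each $(\ell,J)$, the Gibbs variational principle says that $K\cdot\mathrm{KL}$ is at least the conditional mean of $\Psi_a$ minus $\log\int e^{\Psi_a}$. Bound this integral by its sum over the net, average, and use Jensen's inequality. We obtain

$$\tfrac1N\mathbb E\,\mathrm{KL}\ge W-O(Kr)-K^{-1}\log(3/r).$$

Choose $K=\lceil r^{-1/2}\rceil$. ∎

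The mean relative entropy in Lemma 4 equals $-NS$ plus the mutual information between $y$ and $\ell$ given $J$. That information is at most $h$. Combining with (15), at quiet times,

$$h/N\ \ge\ \Sigma+\int_0^sI\,dt-O\big(\sqrt r\log(1/r)\big). \tag{16}$$

*4.3 How many states there are.*

**Lemma 5.** $\limsup_N\frac1N\mathbb E\log(|\mathcal N|+1)\le\Sigma+o_r(1)$, *where $o_r(1)\to0$ as $r\to0$.*

*Proof.* At a fixed point of $\mathbb S$, the matrix $\nabla^2H$ restricted to the tangent space is a GOE matrix with spectral radius $2\sqrt{pn}$. Its spectral measure deviates from the semicircle law with probability $e^{-\Omega(N^2)}$ [10]. A union bound over a net, with the bound on third derivatives, shows that the semicircle law holds at all points simultaneously, with probability tending to one (compare [11]).

At $a\in\mathcal N$, the Hessian on the sphere is this matrix shifted by $-pH(a)/N=2\sqrt{pn}+O(r^4)$. Put $\Lambda=|\mathrm{Hess}|+r$. The semicircle integral gives

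$$\tfrac1N\log\det\Lambda\le\tfrac12\log(pn)+\tfrac12+o_r(1).$$

Consider the tangent vectors $\xi$ with $\|\Lambda\xi\|\le r^3$. They satisfy $\|\xi\|\le r^2$. The points $(a+\xi)/\|a+\xi\|$ form a region of $\mathbb S$ of relative volume at least $r^{3N}e^{-Nr^4/2-o(N)}/\det\Lambda$. For small $r$, the regions of different $a$ are disjoint. By Taylor's formula, on each of them

$$\|\nabla_{\mathbb S}H\|\le r^3[1+O(r)],\qquad |H/N+E_\infty|=O(r^4).$$

At a fixed point, $H$ is Gaussian with variance $N$, and $\nabla_{\mathbb S}H$ is an independent Gaussian vector with variance $p$ per component. The mean relative volume of the set where both conditions hold is therefore at most

$$\exp N\big[3\log r+\tfrac12-\tfrac12\log p-\tfrac12E_\infty^2+O(r)\big].$$

Divide by the volume of one region. The exponent becomes $\frac12\log n+1-2n/p+o_r(1)=\Sigma+o_r(1)$. On the exceptional event we still have $|\mathcal N|\le(3/r)^N$. Jensen's inequality finishes the proof. ∎

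*4.4 Closing the balance.*

Choose a quiet $u'>u$. At that time, (16), the trivial bound $h\le\mathbb E\log(|\mathcal N|+1)$ and Lemma 5 give

$$\limsup\int_0^{u'/\gamma}I\,dt\le o_r(1).$$

The left side does not depend on $r$, so it is zero. In particular $u$ itself is quiet.

Part (i) of the theorem now follows from Lemma 3, and part (ii) from (16) and Lemma 5. Part (iii) is Lemma 2 applied to $\sigma$ and $\sigma'$, with concentration of their overlap. Every sequence has a subsequence along which this argument applies, so the theorem is proved. ∎

*4.5 What is left out.*

Flatness is proved to leading exponential order, so subexponential differences between the weights remain possible. Since $N\to\infty$ first, there are no activated processes. The system must be cooled slowly; after a sudden quench the balance (12) gives too little entropy to conclude.

The drive is a time-dependent potential, one of the two kinds considered in [3]. A constant non-conservative force releases heat steadily at positive temperature, and is not covered. I have neither assumed nor proved that the slow part of the fluctuation-dissipation plot is straight.

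Homogeneity of the Hamiltonian is essential to the argument. It makes the bound of Lemma 2 coincide with the marginal level. Mixed models have a richer dynamics [12], and I make no claim about them.

*4.6 Relation with earlier work.*

The threshold picture of the dynamics is due to Cugliandolo and Kurchan [13], and its driven version was developed in [3,14]. The link between effective temperature and complexity is discussed in [3,15]. The review [16] summarizes the agreement of mean-field observables with flat averages. These works compare the dynamics and the ensemble observable by observable, within an ansatz for the slow sector. They do not determine the entropy of the states visited.

For cooling alone, flatness is suggested by state-following and iso-complexity arguments [17]. There one assumes equilibrium down to the transition, and follows each state afterwards. By part (iii), no state can be followed under strain, and yet the measure survives.

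The closest rigorous result is Sellke's [6]. He showed that undriven Langevin dynamics reaches the energy $-E_\infty$ in the low-temperature limit, using the bound of [7] and a Lipschitz approximation like that of section 2.3. That result concerns the level reached, and not the weights within it.

The use of many copies in Lemma 4 is borrowed from Subag's treatment of the TAP free energy [18]. The expansion in Lemma 2 is close in spirit to the tree expansions of iterative algorithms [19].

## 5 Conclusion

For the slowly driven $p$-spin glass, Edwards' equiprobability holds to leading exponential order. The proof needs no mixing among blocked states. The absence of a yield stress keeps the entropy from falling, and the number of threshold states keeps it from rising. The two bounds coincide, which also explains why the form of the slow drive is irrelevant. It would be interesting to know whether, in systems that do have a yield stress, the departure from flatness can be measured by the work dissipated.
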